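\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=27mm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{thm}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\GG}{\mathcal G}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\saw}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|#1|_{\TT}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\avg}{avg}

\begin{document}
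\title[Digit sums and planar monomials]{A gap theorem for digit sums, uniform in the degree, and the planar monomials in all but finitely many characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We start from the digit sum inequality satisfied by a planar monomial $x^d$ over $\F_{p^n}$, and solve a real analogue of it on finite abelian groups. Five further sections reduce the original inequality to the real one, with no restriction on the size of $n$ relative to $p$. The outcome is a gap theorem with absolute constants. It shows that there is a single $p_0$ such that, for every prime $p>p_0$ and every $n$, each planar monomial over $\F_{p^n}$ is of the form $x^{p^a+p^b}$. A last section draws the same conclusion for bent monomials in odd degree. We obtain no numerical value for $p_0$.
\end{abstract}

\tableofcontents

\section*{Introduction}
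The Dembowski--Ostrom conjecture for monomials asserts that in characteristic $p\ge5$ every planar monomial is of the form $x^{p^a+p^b}$. Section 1 recalls what is known about it, and the inequality $V(dx)\le V(x)+1/2$ for Kubert's function which planarity of $x^d$ implies. Section 2 determines the solutions of a real analogue of this inequality. In Sections 3 to 5 we consider a sequence of approximate counterexamples, with $p\to\infty$ and $n$ arbitrary, and show that multiplication by $d$ turns small random digits into pairwise independent ones. In Sections 6 and 7 we construct enough small perturbations to make this independence contradict the inequality.

Section 8 contains the main results. There are absolute constants $p_0$ and $\varepsilon>0$ such that, for $p>p_0$ and any $n$, an exponent with $d\equiv2\pmod{p-1}$ and $\gcd(d,p^n-1)=2$ either has the form $p^a+p^b$ or violates the inequality by more than $\varepsilon$. Hence the conjecture holds over every finite field of characteristic $p>p_0$. Section 9 treats bent monomials. The conjecture remains open in the finitely many characteristics $5\le p\le p_0$.

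\section{A criterion for planarity}
Let $p$ be an odd prime, $q=p^n$ and $M=q-1$. A function $f:\F_q\to\F_q$ is \emph{planar} \cite{DO} if $x\mapsto f(x+a)-f(x)$ is bijective for each $a\ne0$. We say that an exponent $d$ is \emph{quadratic} if $d\equiv p^a+p^b\pmod M$ for some $a,b\ge0$.

Write $\TT=\R/\Z$. For $x\in\TT$, denote by
$$\{x\}\in[0,1),\qquad \{x\}^+\in(0,1],\qquad \saw x\in[-1/2,1/2)$$
its representatives, and put $\tn x=|\saw x|$ and $e(x)=\exp(2\pi ix)$. For $x\in\frac1M\Z/\Z$, Kubert's function is
$$V(x)=\frac1n\sum_{i=0}^{n-1}\{p^ix\}.$$
It is unchanged if $n$ is replaced by a multiple. For $0\le r<M$, the number $n(p-1)V(r/M)$ is the sum of the base $p$ digits of $r$.

\begin{lem}\label{criterion}
If $x^d$ is planar over $\F_q$, then $d\equiv2\pmod{p-1}$, $\gcd(d,M)=2$, and
$$V(dx)\le V(x)+\tfrac12\qquad\text{for all }x\in\tfrac1M\Z/\Z.$$
\end{lem}
\begin{proof}
The restriction of $x^d$ to $\F_p$ is planar, so the congruence is Johnson's theorem \cite{Jo}. The value of the gcd is in \cite{CM}. The inequality is \cite[Corollary 1.3]{BB}, where it is deduced from Stickelberger's theorem. (There a vanishing product is represented by $M$ instead of $0$, which makes the inequality stronger.)
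\end{proof}

\begin{rmk}
Planar monomials have been classified for $n\le4$ \cite{Jo,Co,BCV,CL}, for $p\nmid d$ and $(d-1)^4\le q$ \cite{Zi}, and by computer for $q\le2^{30}$ \cite{BF}. The closest earlier work is that of Beierle and Beyne \cite{BB}. They use Lemma \ref{criterion} to treat $n=2^k$ with $p>5$, and they conjecture that digit sums suffice for all $n$ when $p>5$. None of these results covers all the fields of any one characteristic. For $p=3$ there are planar monomials which are not quadratic \cite{CM}.
\end{rmk}

\section{An inequality on finite abelian groups}
For an abelian group $G$ we write elements of $\R[G]$ as $A=\sum_kA_kT^k$. They act on $\R^G$ by $(Aw)_i=\sum_kA_kw_{i+k}$, and $\Z[G]$ acts on $\TT^G$ by the same formula. We put $A(1)=\sum_kA_k$ and $\|A\|_r=(\sum_k|A_k|^r)^{1/r}$. The standard basis of $\R^G$ is $(\delta_j)$.

\begin{lem}\label{pairing}
Let $f(x)$ be either $\saw x$ or $\{x\}-1/2$. Let $c_1,\dots,c_r$ be nonzero linear forms on a finite dimensional real vector space. If $\sum_if(c_i(w))=0$ for almost all $w$, then the $c_i$ can be arranged in opposite pairs.
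\end{lem}
\begin{proof}
Restricting to a generic line through $0$, we may assume that the $c_i$ are real numbers. Since $f$ is odd almost everywhere, we may delete opposite pairs. If any $c_i$ remain, those of largest absolute value are all equal. Their first jump to the right of $0$ is cancelled by no other term.
\end{proof}

\begin{thm}\label{finite}
Let $G$ be a finite abelian group, and let $\beta\in\R[G]$ satisfy $\beta(1)=2$ and
$$\sum_i\{(\beta u)_i\}\le\sum_i\{u_i\}+|G|/2\qquad\text{for all }u\in\R^G.$$
If $|G|$ is odd or $\beta$ is invertible, then $\beta=T^a+T^b$ for some $a,b\in G$.
\end{thm}
\begin{proof}
Replace $u$ by $1/2-u-c$, with $c$ constant, and let $c\downarrow0$. We get
$$\sum_i\saw{u_i}\le\sum_i\{(\beta u)_i\}\qquad\text{for all }u\in\R^G.$$
By oddness, $\sum_i\saw{u_i}=0$ almost everywhere on $\ker\beta$. If $\ker\beta\ne0$, no coordinate vanishes identically on it, and Lemma \ref{pairing} shows that some element of $G$ acts on it as $-1$. This forces $|G|$ to be even. So $\beta$ is invertible under either hypothesis.

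Put $L=2\beta^{-1}$, and view it as a matrix $(L_{ij})$. Each row and each column is a rearrangement of the coefficients of $L$, whose sum is $1$. The inequality becomes
\begin{equation}\label{Phi}
\Phi(x):=\sum_i\saw{(Lx)_i}\le\sum_j\{2x_j\}\qquad\text{for all }x\in\R^G.
\end{equation}

\smallskip
{\it Step 1. The nonzero coefficients of $L$ consist of one $1$ and of opposite pairs.}
For almost all $s$, \eqref{Phi} at $\pm s\delta_0$ gives $\{2s\}-1\le\Phi(s\delta_0)\le\{2s\}$. The number $\saw s$ lies in the interior of this interval of length one, and $\Phi(s\delta_0)\equiv s\pmod1$. Hence $\Phi(s\delta_0)=\saw s$, and Lemma \ref{pairing} applies.

\smallskip
{\it Step 2. We may assume that all the coefficients of $L$ are odd integers.}
Let $S$ be the support of column $0$, let $m=|S|$, and let $I\subset S$ be the set of $i$ for which $L_{i0}$ is an odd integer. By Step 1, $|I|$ is odd. For a vector $\sigma\ge0$ such that $L\sigma$ has no zero entry, put
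$$X(\sigma)=\sum_{i\in I}\sgn(L\sigma)_i.$$
Take $x=\delta_0/2+t\sigma$ in \eqref{Phi} and let $t\downarrow0$. The right side tends to $0$. The terms with $i\notin I$ cancel in the limit, by Step 1, so the left side tends to $-X(\sigma)/2$. As $X(\sigma)$ is odd,
\begin{equation}\label{X}
X(\sigma)\ge1.
\end{equation}

Order the columns at random, and let $\sigma$ decrease so fast along this order that $(L\sigma)_i$ has the sign of the first nonzero entry of row $i$. By Step 1 this sign has mean $1/m$. Thus $X$ has mean $|I|/m$, and \eqref{X} shows that $I=S$ and that $X=1$ for every order.

Now condition on the first column being $j$. The rows $i\in S$ with $L_{ij}\ne0$ contribute a fixed integer to $X$, and each other row of $S$ still contributes $1/m$ on average. So the number of these other rows is $0$ or $m$. That is, every translate of $S$ is equal to $S$ or disjoint from it, and $S$ is a coset of a subgroup $H$. After multiplying $L$ by a group element we have $L\in\Z[H]$. Taking $x$ supported on $H$, we may replace $G$ by $H$. From now on $I=G$, and $m=|G|$ is odd.

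\smallskip
{\it Step 3. All the coefficients of $L$ are $\pm1$.}
Put $s_{ij}=\sgn L_{ij}$ and $l_{ij}=\log|L_{ij}|\ge0$. For $t>0$, the sign of $L_{ij}+tL_{ik}$ is $s_{ij}$ when $t<|L_{ij}/L_{ik}|$, and $s_{ik}$ beyond that point. Compare it with the function equal to $s_{ij}$ for $t<1$ and to $s_{ik}$ for $t>1$, whose sum over $i$ is $1$. With \eqref{X} this gives
$$0\le\int_0^\infty\bigl(X(\delta_j+t\delta_k)-1\bigr)\frac{dt}t=\sum_i(s_{ij}-s_{ik})(l_{ij}-l_{ik}).$$
By Step 1, $\sum_js_{ij}=1$ and $\sum_js_{ij}l_{ij}=0$. Summing over $j$ and $k$, we find $0\le-2\sum_{i,j}l_{ij}$. So every $l_{ij}$ vanishes.

\smallskip
{\it Step 4. Three columns.}
Define $b(j,k,l)$ by
$$\sum_iL_{ij}L_{ik}L_{il}=1-4b(j,k,l).$$
It is $0$ if two of the indices agree. Otherwise put $\sigma=\delta_j+\delta_k+\delta_l$. The number of entries $3$ of $L\sigma$, less the number of entries $-3$, is
$$\tfrac14\sum_i(L_{ij}+L_{ik}+L_{il}+L_{ij}L_{ik}L_{il})=1-b,$$
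so $b=b(j,k,l)$ is an integer. The entries of $L\sigma$ sum to $3$, so the corresponding difference for the entries $\pm1$ is $3b$. Then \eqref{X} reads $1+2b\ge1$, while \eqref{Phi} at $x=\sigma/5$ reads $b-2/5\le6/5$. Hence $b\in\{0,1\}$.

\smallskip
{\it Step 5. Four columns.}
Let $Z$ be the set of rows with $L_{ij}=L_{ik}=L_{il}$. For any column $h$,
$$\sum_{i\in Z}L_{ih}=\tfrac14\sum_iL_{ih}(1+L_{ij}L_{ik}+L_{ij}L_{il}+L_{ik}L_{il})=1-b(j,k,h)-b(j,l,h)-b(k,l,h).$$
The left side is congruent modulo $2$ to $|Z|$, and so to $1-b(j,k,l)$. Therefore the four values of $b$ on any four columns have even sum. If $b(j,k,l)=1$, the right side is thus at most $0$ for every $h$. Summing over $h$ gives $|Z|\le0$, and then the right side is $0$ for every $h$. We have shown that $b$ vanishes on any three columns on which some row is constant, and that the four values of $b$ on four columns are never all $1$.

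\smallskip
{\it Step 6. Conclusion.}
If $m=1$ then $\beta=2$. Otherwise fix a row. Let $P$ and $N$ be the sets of columns where it equals $1$ and $-1$; they have sizes $(m+1)/2$ and $(m-1)/2$. By Step 5, $b$ vanishes on triples inside $P$ and on triples inside $N$. Fix $j_0\in P$ and $\nu_0\in N$. For $j\in P$ and $\nu\in N$ put
$$f(j,\nu)=b(j_0,j,\nu)+b(j_0,\nu_0,\nu)\pmod2.$$
The parity rule of Step 5 gives, for $j,k\in P$ and $\nu,\nu'\in N$,
$$b(j,k,\nu)\equiv f(j,\nu)+f(k,\nu),\qquad b(j,\nu,\nu')\equiv f(j,\nu)+f(j,\nu').$$
Let $F_j=\{\nu\in N:f(j,\nu)=1\}$. If $\nu\in F_j\setminus F_k$ and $\nu'\in F_k\setminus F_j$, all four values of $b$ on $j,k,\nu,\nu'$ would be $1$. So the $F_j$ form a chain.

Summing the definition of $b$ over $l$, we get for $j,k\in P$
$$\sum_iL_{ij}L_{ik}=m-4|F_j\triangle F_k|.$$
No two columns are equal. Indeed, $L$ would then be invariant under a nontrivial subgroup, and its integer coefficients could not sum to $1$. So the $|N|+1$ sets $F_j$ are distinct, and they include both $\emptyset$ and $N$. The two corresponding columns $j,k$ have inner product $2-m$, so they agree in exactly one row $i$. Hence $L(\delta_j+\delta_k)=2\delta_i$, which says that $\beta\delta_i=\delta_j+\delta_k$.
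\end{proof}

\begin{rmk}
Triple systems in which any four points span $0$ or $2$ triples were classified by Frankl and F\"uredi \cite{FF}. Step 6 is a direct proof of the case we need.
\end{rmk}

\section{Attainable vectors}
A \emph{bad sequence} is a sequence of quadruples $(p,n,d,\varepsilon)$, with $p\to\infty$ and $\varepsilon\to0$, each satisfying the following conditions.
\begin{enumerate}[\rm(a)]
\item $d\equiv2\pmod{p-1}$.
\item Either $n$ is odd or $\gcd(d,M)=2$.
\item $V(dx)\le V(x)+1/2+\varepsilon$ for all $x\in\frac1M\Z/\Z$.
\item $d$ is not quadratic modulo $M$, but it is quadratic modulo $p^m-1$ for each proper divisor $m$ of $n$.
\end{enumerate}
Note that $n>1$, by (a) and (d). Nothing is assumed about the growth of $n$.

Until the end of Section 7 we suppose given a bad sequence, and we work towards a contradiction. All objects depend on the term of the sequence unless they are said to be fixed, and limits are taken along the sequence. A subsequence of a bad sequence is bad. So we may pass to subsequences freely, and each nonexistence statement below holds along every subsequence.

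We index $\R^n$ and $\TT^n$ by $\Z/n\Z$. For $r\in\Z/M\Z$ define $[r]\in\TT^n$ by $[r]_i=p^ir/M$, and put
$$\Gamma=\{([r],[dr]):r\in\Z/M\Z\}\subset\TT^n\times\TT^n.$$
This is a group of order $M$, stable under $T$. We measure the distance between two points of a torus by the average of $\tn{\cdot}$ over the coordinates of their difference. A random vector $(u,v)\in\TT^n\times\TT^n$ is \emph{attainable} if its expected distance to $\Gamma$ tends to $0$. Real vectors are first reduced modulo $1$.

Sums and differences of attainable vectors are attainable, whatever their joint law. By (a), $\Gamma$ contains the constant vectors $(c,2c)$ with $(p-1)c\in\Z$. So $(c,2c)$ is attainable for every real $c$.

Choose $j\in\Z/n\Z$ uniformly and independently of $(u,v)$. Along a subsequence, $(u_j,v_j)$ converges in law to some $(X,Y)\in\TT^2$. We call this a \emph{limit law} of $(u,v)$.

\begin{lem}\label{limit}
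Any limit law $(X,Y)$ of an attainable vector satisfies $\E\{Y\}\le\E\{X\}^++1/2$.
\end{lem}
\begin{proof}
Replacing the vector by a nearest point of $\Gamma$ does not change the limit law. Then (c) gives $\E\{v_j\}\le\E\{u_j\}^++1/2+\varepsilon$. On $\TT$ the function $\{\cdot\}$ is lower semicontinuous and $\{\cdot\}^+$ is upper semicontinuous, so we may pass to the limit.
\end{proof}

For $A\in\Z[\Z/n\Z]$ put $A(p)=\sum_kA_kp^k\in\Z/M\Z$, so that $A[r]=[A(p)r]$. We call $A$ \emph{short} if $\|A\|_1$ is bounded along the sequence, and \emph{positive} if it is nonzero with nonnegative coefficients. A pair $(B,A)$ of short elements is \emph{admissible} if $(Bw,Aw)$ is attainable for every random $w\in\TT^n$.

\begin{lem}\label{admissible}
Let $A$ and $B$ be short.
\begin{enumerate}[\rm(i)]
\item If $B(p)d\equiv A(p)\pmod M$, then $(B,A)$ is admissible.
\item If $(B,A)$ is admissible, then $A(1)=2B(1)$ for all but finitely many terms.
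\end{enumerate}
\end{lem}
\begin{proof}
(i) For $r=\sum_{j\in\Z/n\Z}r_jp^j$, with arbitrary integers $r_j$, we have
\begin{equation}\label{digits}
[r]_i\equiv\sum_{l\ge1}r_{-i-l}\,p^{-l}\pmod1.
\end{equation}
So any $w$ lies within $1/p$ of some $[r]$ in every coordinate. The point $(B[r],A[r])$ belongs to $\Gamma$.

(ii) Otherwise we may assume that $A(1)-2B(1)$ is a fixed nonzero integer. Taking $w$ constant and adding vectors $(c,2c)$, we see that every pair of constants is attainable. The pair $(1/8,7/8)$ contradicts Lemma \ref{limit}.
\end{proof}

\begin{lem}\label{move}
Suppose that $(0,v)$ is attainable, with a limit law $(0,Y)$ such that $Y$ is symmetric and $\PP(Y=0)=0$. Then there is no admissible pair $(B,A)$ with $B$ positive.
\end{lem}
\begin{proof}
Suppose there is one. We may assume that $B(1)\ge1$ is fixed and that $\|A\|_1,\|B\|_1\le C$. Fix $0<\delta<1/2$ with $\PP(\tn Y\le\delta)\le1/(2C)$. Let $J$ be the set of $i$ such that $\tn{v_{i-k}}>\delta$ whenever $A_k\ne0$. We may assume that $\E|J|/n\to\alpha$, and then $\alpha\ge1/2$. Put $t=\delta/(2C)$ and fix $0<c<\delta/4$. The vector
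$$(c+tB\one_J,\ v+2c+tA\one_J)$$
is attainable. Let $(X',Y')$ be a limit law of it.

The first component has all its entries in $[c,\delta]$, so $\E\{X'\}^+=c+tB(1)\alpha$. In the second component, $(A\one_J)_j\ne0$ forces $\tn{v_j}>\delta$, and the quantity added to $v_j$ has absolute value at most $2c+\delta/2<\delta$. So $v_j$ can reach or cross an integer only if $\tn{v_j}\le2c$. Since $\E\{Y\}=1/2$ and $A(1)=2B(1)$,
$$\E\{Y'\}\ge\tfrac12+2c+2tB(1)\alpha-\PP(\tn Y\le2c).$$
Lemma \ref{limit} now gives $t/2\le\PP(\tn Y\le2c)$, which is false for small $c$.
\end{proof}

\section{Passage to finite groups}
Let $(B,A)$ be admissible. After passing to a subsequence, we may list the union of the two supports as $k_1,\dots,k_s$, with $s$ and the coefficients fixed. Consider the homomorphisms $\Z^s\to\Z/n\Z$ which send the standard basis to the $k_i$. By a diagonal argument, we may assume that each element of $\Z^s$ lies either in all but finitely many of their kernels, or in only finitely many. The elements of the first kind form a finitely generated subgroup. Let $\GG$ be the quotient of $\Z^s$ by this subgroup.

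Discarding finitely many terms, we get homomorphisms $\pi:\GG\to\Z/n\Z$ which are eventually injective on each finite subset. The elements $B$ and $A$ are the images under $\pi$ of fixed elements $\tilde B,\tilde A\in\Z[\GG]$.

\begin{lem}\label{transplant}
For any homomorphism $\phi$ from $\GG$ to a finite abelian group $G$, and any $w\in\R^G$,
$$\sum_{i\in G}\{(\phi(\tilde A)w)_i\}\le\sum_{i\in G}\{(\phi(\tilde B)w)_i\}+|G|/2.$$
\end{lem}
\begin{proof}
Choose finite sets $F\subset\GG$ with $|F\cap(F-k)|/|F|\to1$ for each $k$ in the supports of $\tilde A$ and $\tilde B$. Let them grow so slowly that $\pi$ is injective on each $F\cup(F-k)$. Order $\Z/n\Z$ at random. For $i\in\Z/n\Z$, define $f(i)\in F$ by requiring that $i-\pi(f(i))$ be the first element of $i-\pi(F)$. Then $f(i+\pi(k))=f(i)+k$ with probability $|F\cap(F-k)|/|F\cup(F-k)|$, which tends to $1$.

Choose $g\in G$ uniformly and put $w'_i=w_{\phi(f(i))+g}$. The limit law of $(Bw',Aw')$ is that of $((\phi(\tilde B)w)_i,(\phi(\tilde A)w)_i)$, with $i$ uniform in $G$. Add $(c,2c)$, apply Lemma \ref{limit}, and let $c\downarrow0$.
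\end{proof}

\begin{rmk}
Lemma \ref{transplant} makes an approximate inequality exact by repeating one pattern many times. Repetition is used for the same purpose, with a single period, in the digit sum arguments of \cite[\S6]{KRT}.
\end{rmk}

\begin{prop}\label{invertible}
There is no admissible pair $(B,A)$ such that $B$ is invertible in $\Q[\Z/n\Z]$ and such that either $n$ is odd or $A$ is invertible too.
\end{prop}
\begin{proof}
Suppose there is one. Fix a term of the sequence, and apply Lemma \ref{transplant} with $\phi$ equal to the map $\pi$ of that term. By Lemma \ref{admissible}(ii), Theorem \ref{finite} applies to $\beta=B^{-1}A$ for all but finitely many terms. Hence $A=(T^a+T^b)B$. Since $B$ is surjective on $\TT^n$, the pair $(1,T^a+T^b)$ is admissible.

By (d), $d'=d-p^a-p^b$ is nonzero modulo $M$. Choose $r$ uniformly among the residues with $d'r\ne0$, and put $v=[d'r]$. Then
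$$(0,v)=([r],[dr])-([r],(T^a+T^b)[r])$$
is attainable. Each $v_j$ is uniform on the nonzero elements of a subgroup of $\TT$, of some order $h\ge2$. So it is symmetric, and $\PP(\tn{v_j}\le\delta)\le2h\delta/(h-1)\le4\delta$ for all $\delta>0$. This contradicts Lemma \ref{move}.
\end{proof}

\begin{lem}\label{minus}
Let $a\ge1$ be a fixed integer, and let the order of $k\in\Z/n\Z$ tend to infinity. If $(a(1-T^k),A)$ is admissible, then along a subsequence there is an admissible pair $(a(1+T^l),A')$.
\end{lem}
\begin{proof}
View $k$ in $\GG$, and let $\bar A$ be the image of $\tilde A$ in $\Z[\GG/\Z k]$. We claim that $(1+T^l)\bar A=0$ for some $l\in\GG$. This is clear if $\bar A=0$. Otherwise let $S$ be the support of $\bar A$, and choose a finite quotient $\phi:\GG/\Z k\to G$ which is injective on $S+S-S$. Lemma \ref{transplant} gives
$$\sum_i\bigl(\{(\phi(\bar A)w)_i\}-\tfrac12\bigr)\le0$$
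for all $w$. By oddness, equality holds for almost all $w$. Lemma \ref{pairing} shows that two rows of $\phi(\bar A)$ are opposite. So $\phi(\bar A)$ changes sign under translation by some element of $G$, which must be $\phi(l)$ with $l\in S-S$. The injectivity of $\phi$ on $S+S-S$ proves the claim.

It follows that $(1+T^l)\tilde A=(1-T^k)\tilde A'$ for some $\tilde A'\in\Z[\GG]$. Let $A'=\pi(\tilde A')$. Applying the given pair to $(1+T^l)w$, we see that $(a(1+T^l)w',A'w')$ is attainable whenever $w'=(1-T^k)w$. Any element of $\TT^n$ can be brought to this form by changing one coordinate in each coset of $\Z k$. That is a proportion $o(1)$ of the coordinates.
\end{proof}

\section{Pairwise independence}
For $B\in\Z[\Z/n\Z]$, let $\wt(B)$ be the least value of $\|A\|_1$ among the $A\in\Z[\Z/n\Z]$ with $A(p)\equiv B(p)d\pmod M$. If $B$ is short and $\wt(B)$ is bounded, then $B$ is the first entry of an admissible pair, by Lemma \ref{admissible}(i).

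Let $2/p\le\eta\le1$ and $H=\lceil\eta p\rceil$. Let $r=\sum_jr_jp^j$, where the $r_j$ are independent and each is the difference of two independent uniform elements of $\{1,\dots,H\}$. Put $v(\eta)=[dr]$. By \eqref{digits}, the coordinates of $[r]$ are $O(\eta)$. So $(0,v(\eta))$ is attainable whenever $\eta\to0$.

\begin{lem}\label{fourier}
There is an absolute $c>0$ such that, for all $B\in\Z[\Z/n\Z]$ and all $j$,
$$0\le\E\,e\bigl((Bv(\eta))_j\bigr)\le(1+c\eta^2\wt(B))^{-1}.$$
\end{lem}
\begin{proof}
Put $\theta_i=\saw{p^iB(p)d/M}$. The expectation is
$$\prod_i\Bigl|\frac1H\sum_{h=1}^He(h\theta_i)\Bigr|^2\le\prod_i(1+4cH^2\theta_i^2)^{-1}\le\Bigl(1+4cH^2\sum_i\theta_i^2\Bigr)^{-1},$$
by the usual estimate for the Fej\'er kernel. The numbers $a_i=p\theta_i-\theta_{i+1}$ are integers, and $\sum_{i=0}^{n-1}a_ip^{n-1-i}=M\theta_0\equiv B(p)d$. Hence $\sum_ia_i^2\ge\wt(B)$. Finally, $|\theta_{i+1}|\le1/2$ gives $|\theta_i|\ge|a_i|/(2p)$.
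\end{proof}

\begin{prop}\label{nopositive}
There is no admissible pair $(B,A)$ with $B$ positive.
\end{prop}
\begin{proof}
We first show that $\wt(a)\to\infty$ for each fixed integer $a\ne0$. If not, then along a subsequence $ad\equiv A(p)$ with $A$ short. By Proposition \ref{invertible}, we may assume that $n$ is even and $A$ is not invertible. So $A$ is divisible by a cyclotomic factor of $T^n-1$. The value of that factor at $p$ is at least $p-1$, and it divides $\gcd(ad,M)$. But this gcd divides $2a$, by (b), a contradiction.

Let $\eta\to0$ so slowly that $\eta^2\wt(a)\to\infty$ for every fixed $a\ne0$. By Lemma \ref{fourier}, the coordinates of $v(\eta)$ tend in law to the uniform distribution. Now apply Lemma \ref{move}.
\end{proof}

\begin{cor}\label{rough}
The least prime factor of $n$ tends to infinity.
\end{cor}
\begin{proof}
Suppose that $n=\ell m$ with $\ell>1$ fixed, and put $B=\sum_{i=0}^{\ell-1}T^{im}$. Then $B(p)=M/(p^m-1)$, so (d) gives $B(p)d\equiv B(p)(p^a+p^b)\pmod M$ for some $a,b$. Thus $(B,B(T^a+T^b))$ is admissible, contrary to Proposition \ref{nopositive}.
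\end{proof}

\begin{thm}\label{independent}
There is an attainable vector $(0,v)$ such that the law of $(v_j,v_{j+k})$ tends to the uniform law on $\TT^2$, uniformly in $j$ and in $k\ne0$.
\end{thm}
\begin{proof}
Fix integers $(a,b)\ne(0,0)$. We claim that $\min_{k\ne0}\wt(a+bT^k)\to\infty$. If not, then along a subsequence there is an admissible pair $(a+bT^k,A)$ with $k\ne0$. By Corollary \ref{rough}, we may assume that $n$ is odd and that the order of $k$ tends to infinity. If $a+b\ne0$, then $a+bT^k$ is invertible, because $1$ is the only real $n$-th root of unity. This contradicts Proposition \ref{invertible}. If $a+b=0$, we may assume $a>0$, and Lemma \ref{minus} contradicts Proposition \ref{nopositive}.

Take $v=v(\eta)$, with $\eta\to0$ slowly enough. Lemma \ref{fourier} shows that each nontrivial Fourier coefficient of $(v_j,v_{j+k})$ tends to $0$, uniformly in $j$ and $k\ne0$.
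\end{proof}

\section{Tangent pairs}
Let $\Lambda\subset\R^{2n}$ be the inverse image of $\Gamma$. It is a $T$-stable lattice of covolume $1/M$. In this section $|\cdot|$ and $\dist$ are Euclidean, and $\omega$ is uniform in $\{\pm1\}^n$.

\begin{thm}\label{operator}
There is a symmetric operator $P$ on $\R^{2n}$ with the following properties.
\begin{enumerate}[\rm(i)]
\item $P$ commutes with $T$, and $0\le P\le1$.
\item $\tr P\ge(1-o(1))n$.
\item For each fixed $K$ we have $\E\dist(PQ\omega,\Lambda)^2=o(n)$, uniformly over linear maps $Q:\R^n\to\R^{2n}$ of operator norm at most $K$.
\end{enumerate}
\end{thm}
\begin{proof}
(i) Let $\xi$ be a standard Gaussian vector in $\R^{2n}$. For $\tau>0$, let $Z$ be the image of $\tau\xi$ in $\R^{2n}/\Lambda$, and put
$$P_\tau=\E\Cov(\xi\mid Z)=1-\Cov(\E[\xi\mid Z]).$$
Every $P_\tau$ satisfies (i).

\smallskip
(ii) Let $f$ be the density of $Z$, and $h(Z)=-\int f\log f$. The conditional law of $\xi$ given $Z$ is discrete, and its mean Shannon entropy is
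$$\mathcal H(\tau)=2n\log\tau+n\log(2\pi e)-h(Z).$$
The heat equation gives $\tau\,dh(Z)/d\tau=\tau^2\int|\nabla f|^2/f$. Also $(\nabla f/f)(Z)=-\E[\xi\mid Z]/\tau$. Hence $\tau\mathcal H'(\tau)=\tr P_\tau$.

Put $\tau_0=1/(p+1)$. Every nonzero $(u,v)\in\Lambda$ has a coordinate of absolute value at least $\tau_0$. Indeed, otherwise the integers $pu_i-u_{i+1}$ all vanish, so $u=0$, and then $v$ is integral and hence zero. Thus for $\tau=\tau_0$ the vector $\xi$ is determined by $Z$ and the integer parts of the coordinates of $\xi$. This gives $\mathcal H(\tau_0)=O(n)$.

Put $\tau_1=1/\log p$. Since $h(Z)\le-\log M$, we have $\mathcal H(\tau_1)\ge n\log p-O(n\log\log p)$. As $\log(\tau_1/\tau_0)\le\log p$, some $\tau\in[\tau_0,\tau_1]$ has $\tr P_\tau\ge(1-o(1))n$. We take $P=P_\tau$ for this $\tau$, and note that $\tau\to0$.

\smallskip
(iii) Put $N=\lceil\tau^{-3/2}\rceil$ and $\rho=1/(N\tau)\le\tau^{1/2}$. For $x\in\R^{2n}$ define
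$$\Psi(x)=\inf_W\bigl(|x-N\,\E W|^2+N\,\E|W|^2\bigr),$$
where $W$ runs over square integrable random elements of $\Lambda$. Taking mixtures of laws shows that $\Psi$ is convex. Summing $N$ independent copies of $W$ shows that $\dist(x,\Lambda)^2\le\Psi(x)$.

Write $\xi=\rho g+\sqrt{1-\rho^2}\,g'$, with $g$ and $g'$ independent standard Gaussian vectors. Given these, draw $\xi'$ afresh from the conditional law of $\xi$ given $Z$. Then $\tau(\xi-\xi')\in\Lambda$, and $\E|\xi-\xi'|^2=2\tr P\le4n$. The function $F(\xi)=\xi-\E[\xi\mid Z]$ satisfies
$$\E F=0,\qquad\E[F\xi^{t}]=P,\qquad\E|F|^2\le2n.$$
So its Hermite expansion starts with the linear term $P\xi$. Conditioning on $g$ multiplies the term of degree $k$ by $\rho^k$. Therefore
$$\E\bigl|\E[\xi-\xi'\mid g]-\rho Pg\bigr|^2\le2n\rho^4.$$
For each value of $g$, let $W$ have the conditional law of $\tau(\xi-\xi')$. We obtain
$$\E\Psi(Pg)\le2n\rho^2+4nN\tau^2=o(n).$$

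Suppose that $Q$ has norm at most $\sqrt{2/\pi}$, and put $Q_1=\sqrt{\pi/2}\,Q$. We can realize $g$ as $Q_1g_1+(1-Q_1Q_1^t)^{1/2}g_2$, with $g_1$ and $g_2$ independent standard Gaussian vectors. If $\omega$ is the vector of signs of $g_1$, then $\E[g\mid\omega]=Q\omega$. By Jensen's inequality, $\E\Psi(PQ\omega)\le\E\Psi(Pg)$. This proves (iii) for such $Q$. Since $\Lambda$ is a group, the general case follows on multiplying by a fixed integer.
\end{proof}

\begin{rmk}
The derivative formula in (ii) is de Bruijn's identity, in the form of the relation between information and mean square error of \cite{GSV}. Summing independent copies in (iii) is Maurey's method \cite{Pi}. Theorem \ref{operator} is similar in spirit to the reverse Minkowski theorem \cite{RS}, which we do not need.
\end{rmk}

Call a pair $(\lambda,\kappa)$ in $\R[\Z/n\Z]$ \emph{tangent} if $\|\lambda\|_2$ and $\|\kappa\|_2$ are bounded and $(\lambda\zeta,\kappa\zeta)$ is attainable whenever $\zeta_i=a_i\omega_i$, with $a\in[0,1]^n$ any random vector independent of $\omega$. By (i), we may view $P$ as a $2\times2$ matrix over $\R[\Z/n\Z]$. For a character $\chi$ of $\Z/n\Z$ we write $\hat f(\chi)=\sum_kf_k\chi(k)$.

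\begin{cor}\label{tangent}
If $\hat f$ and $\hat g$ are uniformly bounded, then $P(f,g)$ is tangent. A pair which, for each fixed $\delta>0$, is eventually within $\delta$ of some tangent pair in the norm $\|\cdot\|_2$ is itself tangent.
\end{cor}
\begin{proof}
For the first assertion, condition on $a$ and apply Theorem \ref{operator}(iii) to $Q:\omega\mapsto(f\zeta,g\zeta)$. The second follows from $\E|\kappa\zeta|^2\le n\|\kappa\|_2^2$.
\end{proof}

\section{Integrality of the tangent pairs}
Throughout this section, $v$ is the random vector of Theorem \ref{independent}, and $\omega$ is independent of $v$.

\begin{lem}\label{sparse}
There is no tangent pair $(\lambda,\kappa)$ with $\kappa_0=1$ and $\|\lambda\|_4\le1/20$.
\end{lem}
\begin{proof}
Suppose there is one, with $\|\lambda\|_2,\|\kappa\|_2\le K$. Fix a small $t>0$. Put $c=t/10$ and $v'=v+2c$. Let $I$ be the set of $i$ with $\{v'_i\}<t$, and put $\zeta_i=t\one_I(i)\omega_i$. The vector $(c+\lambda\zeta,v'+\kappa\zeta)$ is attainable. Let $(X,Y)$ be a limit law of it.

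Write $(\kappa\zeta)_j=\zeta_j+R_j$. We may assume that $(v'_j,\zeta_j,R_j)$ converges in law to $(U,S,R)$. Here $U$ is uniform, and $S$ is $\pm t$ with equal probability when $\{U\}<t$, and $0$ otherwise. So $\E\{U+S\}=1/2+t/2$, and $U+S$ has density at most $2$.

Given $v$, the variable $R_j$ is independent of $\omega_j$, and it has second moment $t^2\sum_{k\ne0}\kappa_k^2\one_I(j+k)$. By Theorem \ref{independent} and Fatou's lemma, it follows that $\E[R^2\mid U,S]\le K^2t^3$. Therefore
$$\PP(\tn{U+S}\le|R|)\le4\int_0^\infty\min(1,K^2t^3/x^2)\,dx=8Kt^{3/2}.$$
Outside this event, $\{U+S+R\}=\{U+S\}+R$. Thus
$$\E\{Y\}\ge\tfrac12+\tfrac t2-9Kt^{3/2}.$$

For the first component, Theorem \ref{independent} gives
$$\E(\lambda\zeta)_j^4\le3t^4\,\E\Bigl(\sum_k\lambda_k^2\one_I(j+k)\Bigr)^2\le3t^4(20^{-4}t+K^4t^2)+o(1).$$
When $|x|<c$ we have $\{c+x\}^+<2c$. By Markov's inequality,
$$\E\{X\}^+\le\tfrac t5+\tfrac{3t}{16}+3\cdot10^4K^4t^2.$$
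Since $1/5+3/16<1/2$, this contradicts Lemma \ref{limit} for small $t$.
\end{proof}

\begin{prop}\label{graph}
There is a tangent pair $(1,\beta)$ with $\|\beta\|_{4/3}\le20$.
\end{prop}
\begin{proof}
Let $\mathcal C$ be the compact convex set of pairs $(\lambda,\kappa)=P(f,g)$, where $f$ and $g$ are real and $|\hat f|^2+|\hat g|^2\le1$ at every $\chi$. We have
$$\max_{\mathcal C}\,(\kappa_0-20\|\lambda\|_4)\to0.$$
Otherwise, along a subsequence, we could divide a maximizing pair by its $\kappa_0$, and Corollary \ref{tangent} would contradict Lemma \ref{sparse}.

Now $20\|\lambda\|_4$ is the maximum of $(\beta\lambda)_0$ over the ball $\|\beta\|_{4/3}\le20$. By the minimax theorem, some $\beta$ in this ball has $\max_{\mathcal C}(\kappa-\beta\lambda)_0\to0$. By Fourier inversion, this says that
\begin{equation}\label{row}
\avg_\chi\bigl|(-\hat\beta(\chi),1)\hat P(\chi)\bigr|\to0.
\end{equation}
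Here $\hat P(\chi)$ is a Hermitian $2\times2$ matrix with eigenvalues in $[0,1]$, and $\avg_\chi\tr\hat P(\chi)\ge1-o(1)$.

Let $x(\chi)$ be the unit column vector along $(1,\hat\beta(\chi))$, and $y(\chi)$ a unit vector orthogonal to it. By \eqref{row}, $\avg y^*\hat Py\to0$. Hence $\avg(1-x^*\hat Px)\to0$. Moreover $|x-\hat Px|^2\le1-x^*\hat Px\le1$, and the Hausdorff--Young inequality gives $\avg|\hat\beta|^4\le20^4$. By Cauchy--Schwarz,
$$\|(1,\beta)-P(1,\beta)\|_2^2=\avg\,(1+|\hat\beta|^2)\,|x-\hat Px|^2\to0.$$

For fixed $\delta>0$, let $\beta'$ be obtained from $\beta$ by deleting the coefficients of absolute value at most $\delta$. Then $\|\beta'\|_1=O(\delta^{-1/3})$ and $\|\beta-\beta'\|_2=O(\delta^{1/3})$. By Corollary \ref{tangent}, each $P(1,\beta')$ is tangent, and therefore so is $(1,\beta)$.
\end{proof}

\begin{prop}\label{integral}
If $(1,\beta)$ is tangent, then $\max_k\tn{\beta_k}\to0$.
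\end{prop}
\begin{proof}
Suppose that $\tn{\beta_{k_0}}$ is bounded away from $0$ along a subsequence. Fix a small $t>0$, and put $h_i=\sin(2\pi v_{i-k_0})$. Given $v$, choose the $a_i\in\{0,1\}$ independently, with $a_i=1$ having probability $(1+th_i)/4$. Put $\zeta_i=a_i\omega_i$. As $\zeta$ is integral, $(0,v+\beta\zeta)$ is attainable. Let $(0,Y)$ be a limit law of it.

Fix an integer $r\ge1$. Put $\alpha_k=(1-\cos2\pi r\beta_k)/4\in[0,1/2]$ and $b_k=\alpha_k/(1-\alpha_k)$. Then
$$\E\bigl[e(r(\beta\zeta)_j)\mid v\bigr]=\prod_k\bigl(1-(1+th_{j+k})\alpha_k\bigr)=\frac{\prod_k(1-th_{j+k}b_k)}{\prod_k(1+b_k)}.$$
Expand the numerator in powers of $t$, multiply by $e(rv_j)$, and take expectations. The terms of degree at least $2$ contribute at most $t^2$ in absolute value. The constant term contributes $o(1)$. The linear terms have weights $w_k=b_k/\prod_l(1+b_l)$, whose sum is at most $1$. By Theorem \ref{independent}, those with $k\ne k_0$ contribute $o(1)$ in total.

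The remaining term is $-tw_{k_0}\E[e(rv_j)\sin2\pi v_j]$. It tends to $0$ if $r\ge2$. For $r=1$, we have $\sum_kb_k=O(\|\beta\|_2^2)$, and $b_{k_0}$ is bounded away from $0$. So we may assume that $w_{k_0}\to w>0$, with $w$ independent of $t$. We conclude that
$$\E\sin2\pi Y=-tw/2+O(t^2),\qquad|\E e(rY)|\le t^2\quad(r\ge2).$$

Adding $(c,2c)$ and applying Lemma \ref{limit}, we get $\E\{Y+2c\}\le1/2+c$ for $0<c<1$. Average this over $0<c<t^2$, using
$$\{y\}=\frac12-\sum_{r\ge1}\frac{\sin2\pi ry}{\pi r}.$$
The averaging multiplies the $r$-th Fourier coefficient by a factor of absolute value at most $\min(1,1/(rt^2))$. For $r=1$ this factor is $1+O(t^2)$. Hence
$$\frac{tw}{2\pi}\le O\bigl(t^2\log(1/t)\bigr),$$
which is false for small $t$.
\end{proof}

\begin{thm}\label{nobad}
There is no bad sequence.
\end{thm}
\begin{proof}
Take $\beta$ as in Proposition \ref{graph}, and let $A$ be obtained by rounding each of its coefficients to a nearest integer. Since $|A_k|\le|A_k|^{4/3}\le|2\beta_k|^{4/3}$, the element $A$ is short. By Proposition \ref{integral},
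$$\|\beta-A\|_2^2\le20^{4/3}\max_k\tn{\beta_k}^{2/3}\to0.$$
So $(1,A)$ is tangent.

A uniform element $z$ of $\TT^n$ has a lift to $[-1/2,1/2]^n$ of the form $(a_i\omega_i)$. As $A$ is integral, it follows that $(z,Az)$ is attainable. Given any random $w\in\TT^n$, choose $z$ uniform and independent of $w$. Then $w+z$ is uniform too, so
$$(w,Aw)=(w+z,A(w+z))-(z,Az)$$
is attainable. Thus $(1,A)$ is admissible, contrary to Proposition \ref{nopositive}.
\end{proof}

\section{Determination of the planar monomials}
\begin{thm}\label{gap}
There are absolute constants $p_0$ and $\varepsilon>0$ with the following property. Let $p>p_0$ be prime, let $n\ge1$, and let $d\equiv2\pmod{p-1}$. Suppose that $n$ is odd or that $\gcd(d,p^n-1)=2$. If $d$ is not quadratic modulo $p^n-1$, then some $x\in\frac1{p^n-1}\Z/\Z$ satisfies
$$V(dx)>V(x)+\tfrac12+\varepsilon.$$
\end{thm}
\begin{proof}
Suppose not. For each integer $\nu\ge2$ there is then a prime $p>\nu$ for which the assertion fails with $\varepsilon=1/\nu$. Choose a counterexample with $n$ minimal for this $p$ and $\varepsilon$. Conditions (a), (b) and (c) of Section 3 hold, and they pass to every divisor of $n$. So minimality gives (d). We have built a bad sequence, contrary to Theorem \ref{nobad}.
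\end{proof}

\begin{thm}\label{main}
There is an absolute constant $p_0$ such that, for every prime $p>p_0$ and every $n\ge1$, the monomial $x^d$ is planar over $\F_{p^n}$ if and only if
$$d\equiv p^a+p^b\pmod{p^n-1}$$
for some $a,b$ with $n/\gcd(a-b,n)$ odd.
\end{thm}
\begin{proof}
By Lemma \ref{criterion} and Theorem \ref{gap}, a planar exponent is quadratic. By \cite{CM}, the monomial $x^{p^a+p^b}$ is planar exactly when $n/\gcd(a-b,n)$ is odd.
\end{proof}

\begin{rmk}
The argument is by contradiction along a sequence, and it supplies no values for $p_0$ or $\varepsilon$. In particular, it does not decide the conjecture for any specified prime, such as $5$ or $7$.
\end{rmk}

\section{Bent monomials in odd degree}
A function $f:\F_q\to\F_p$ is \emph{bent} if $|\sum_xe((f(x)+\Tr(bx))/p)|^2=q$ for all $b\in\F_q$, where $\Tr$ is the trace to $\F_p$. By Galois conjugation, the nonzero $\F_p$-multiples of a bent function are bent. By orthogonality of characters, $x^d$ is planar if and only if $\Tr(ax^d)$ is bent for every $a\ne0$.

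\begin{cor}
Let $p>\max(p_0,3)$ and let $n$ be odd. If $\Tr(ax^d)$ is bent on $\F_{p^n}$ for some $a$, then $d$ is quadratic.
\end{cor}
\begin{proof}
Let $N_t$ be the number of solutions of $\Tr(ax^d)=t$. For a bent function in odd dimension, one has \cite{Ny}
$$N_t=p^{n-1}\pm p^{(n-1)/2}\Bigl(\frac{t-c}p\Bigr),$$
with the sign and $c\in\F_p$ independent of $t$. The integer $r=\gcd(d,M)$ divides $N_t$ for $t\ne0$. Since $p\ge5$, the Legendre symbol takes both values $\pm1$ at nonzero $t$. So $r$ divides $2p^{(n-1)/2}$, and hence divides $2$. As the $N_t$ are not all equal, $r=2$.

Because $n$ is odd, $\F_p^\times$ contains a nonsquare of $\F_q$. So every element of $\F_q^\times$ has the form $\lambda ab^d$ with $\lambda\in\F_p^\times$ and $b\in\F_q^\times$. Each $\Tr(\lambda ab^dx^d)=\lambda\Tr(a(bx)^d)$ is bent. Thus $x^d$ is planar, and Theorem \ref{main} applies.
\end{proof}

\begin{thebibliography}{BCV}

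\bibitem[BB]{BB} C. Beierle and T. Beyne, A degree bound for planar functions, Combinatorial Theory {\bf 5} (2025), no. 3, Paper 17; arXiv:2407.04570.

\bibitem[BF]{BF} C. Beierle and P. Felke, Classification of planar monomials over finite fields of small order, arXiv:2202.11032.

\bibitem[BCV]{BCV} E. Bergman, R. S. Coulter and I. Villa, Classifying planar monomials over fields of order a prime cubed, Finite Fields Appl. {\bf 78} (2022), 101959.

\bibitem[Co]{Co} R. S. Coulter, The classification of planar monomials over fields of prime square order, Proc. Amer. Math. Soc. {\bf 134} (2006), 3373--3378.

\bibitem[CL]{CL} R. S. Coulter and F. Lazebnik, On the classification of planar monomials over fields of square order, Finite Fields Appl. {\bf 18} (2012), 316--336.

\bibitem[CM]{CM} R. S. Coulter and R. W. Matthews, Planar functions and planes of Lenz--Barlotti class II, Des. Codes Cryptogr. {\bf 10} (1997), 167--184.

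\bibitem[DO]{DO} P. Dembowski and T. G. Ostrom, Planes of order $n$ with collineation groups of order $n^2$, Math. Z. {\bf 103} (1968), 239--258.

\bibitem[FF]{FF} P. Frankl and Z. F\"uredi, An exact result for $3$-graphs, Discrete Math. {\bf 50} (1984), 323--328.

\bibitem[GSV]{GSV} D. Guo, S. Shamai and S. Verd\'u, Mutual information and minimum mean-square error in Gaussian channels, IEEE Trans. Inform. Theory {\bf 51} (2005), 1261--1282.

\bibitem[Jo]{Jo} N. L. Johnson, Projective planes of prime order $p$ that admit collineation groups of order $p^2$, J. Geom. {\bf 30} (1987), 49--68.

\bibitem[KRT]{KRT} N. M. Katz, A. Rojas-Le\'on and P. H. Tiep, A rigid local system with monodromy group the big Conway group $2.\mathsf{Co}_1$ and two others with monodromy group the Suzuki group $6.\mathsf{Suz}$, Trans. Amer. Math. Soc. {\bf 373} (2020), 2007--2044.

\bibitem[Ny]{Ny} K. Nyberg, Constructions of bent functions and difference sets, in: Advances in Cryptology, EUROCRYPT '90, Lecture Notes in Comput. Sci. {\bf 473}, Springer, 1991, 151--160.

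\bibitem[Pi]{Pi} G. Pisier, Remarques sur un r\'esultat non publi\'e de B. Maurey, S\'eminaire d'Analyse Fonctionnelle 1980--1981, Exp. V, \'Ecole Polytechnique, Palaiseau.

\bibitem[RS]{RS} O. Regev and N. Stephens-Davidowitz, A reverse Minkowski theorem, Ann. of Math. {\bf 199} (2024), 1--49.

\bibitem[Zi]{Zi} M. E. Zieve, Planar functions and perfect nonlinear monomials over finite fields, Des. Codes Cryptogr. {\bf 75} (2015), 71--80.

\end{thebibliography}
\end{document}
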